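\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Hrig}{H_{\mathrm{rig}}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\pr}{pr}

\title[Specialization of $K_2$ and higher regulators]{A specialization theorem for $K_2$ and higher regulators in families over a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

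\begin{abstract}
Consider a family of curves over a one-dimensional base, defined over a number field, and classes in its $K_2$ whose regulators are independent on one complex fibre. We prove that these classes are linearly independent on all but finitely many algebraic fibres, with no restriction on the degree. On all but finitely many of the fibres where they are integral, the regulator is injective on their real span, as Beilinson's conjecture predicts. The same holds for the motivic cohomology of any smooth projective family over a curve, in a range that includes Milnor symbols of top degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field, $S$ a smooth geometrically connected curve over $k$ and $f:X\to S$ a smooth projective morphism of relative dimension $d$. We fix integers $a\geq 0$ and $j$ with
$$
2j-a\geq 3
$$
and consider the motivic cohomology group
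$$
H=H^{a+1}_{\cM}(X,\Q(j))=\mathrm{CH}^j(X,2j-a-1)\otimes\Q .
$$
The basic case is $d=a=1$, $j=2$. Then $X$ is a family of curves and $H$ is the kernel of the tame symbols on $K_2(k(X))\otimes \Q$.

A class $\xi\in H$ specializes at each closed point $s$ of $S$ to a class $\xi_s$ on the fibre $X_s$. We ask at which points independent classes can become dependent. The main tool for detecting a class on a fibre is the regulator
$$
r_s:H^{a+1}_{\cM}(X_s,\Q(j))\otimes\R\longrightarrow\bigoplus_{\tau:k(s)\to\C}\frac{H^a(X_{s,\tau},\C)}{F^j+H^a(X_{s,\tau},\R(j))}.
$$
Beilinson \cite{Bei} conjectured that $r_s$ is injective on the real span of the integral classes. These are the classes that extend to a proper regular model over the ring of integers, if necessary after an alteration \cite{Scholl}.

Some classes do not vary with $s$ at all, and we set them aside. For an embedding $\sigma:k\to\C$, each $\xi\in H$ has a topological class in $H^1(S_\sigma,R^af_*\Q(j))$. We call $\xi$ \emph{rigid} if this class is zero, a condition independent of $\sigma$. The rigid classes form a subspace $\Hrig$ of finite codimension, and their regulators are constant along $S_\sigma$.

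\begin{theorem}\label{main}
Suppose that $j>\min\{a,d\}$. There is a finite set $\Sigma$ of closed points of $S$ such that the following holds for every closed point $s\notin\Sigma$.
\begin{enumerate}[(i)]
\item Every $\xi\in H$ with $\xi_s=0$ is rigid.
\item Let $H_s$ be the space of $\xi\in H$ such that $\xi_s$ is integral. Then every $\xi\in H_s\otimes\R$ with $r_s(\xi_s)=0$ lies in $\Hrig\otimes\R$.
\end{enumerate}
\end{theorem}

One set $\Sigma$ serves for all classes, and the degree of $s$ is arbitrary. The hypothesis holds for $K_2$ of curves. It also holds for $H^{d+1}_{\cM}(X,\Q(d+1))$ with $d\geq1$, which contains Beilinson's Eisenstein symbols and the toric symbols of Doran and Kerr \cite{DK}. In practice the theorem is applied in the following form.

\begin{corollary}\label{cor}
Suppose that $j>\min\{a,d\}$ and that $\xi_1,\dots,\xi_r\in H$ have $\R$-linearly independent regulators on one complex fibre of $f$. Then, for all but finitely many closed points $s$, the classes $\xi_{1,s},\dots,\xi_{r,s}$ are linearly independent over $\Q$, and if they are integral their images under $r_s$ are linearly independent over $\R$.
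\end{corollary}

Without the condition on $j$ we do not obtain finiteness, but we bound the degree of the exceptional points.

\begin{theorem}\label{degree}
There is a constant $B$ with the following property. If $[k(s):k]>B$, then every $\xi\in H\otimes \R$ with $r_s(\xi_s)=0$ lies in $\Hrig\otimes\R$.
\end{theorem}

The assumption $2j-a\geq3$ is needed in both theorems. For $2j-a=2$, the coordinate of $\mathbb{G}_{\mathrm m}$ gives a class that vanishes at every root of unity. For $2j-a=1$, a section of a non-isotrivial elliptic surface has infinitely many torsion values. Integrality is needed in Theorem \ref{main}(ii), since $\dim H/\Hrig$ can exceed the dimension of the target of $r_s$ at the rational points $s$.

The model for these results is the specialization of sections of an abelian scheme. N\'eron's theorem gives injectivity at rational points outside a thin set (see \cite{Serre}). When there is no constant part, Silverman \cite{Sil} showed that the exceptional points have bounded height. Finiteness holds when the relations are unlikely in the sense of Zilber and Pink. This was proved by Masser and Zannier \cite{MZ} for two torsion conditions and by Barroero and Capuano \cite{BC16,BC20} for linear relations. Recently Barroero, Capuano, Ge and Tropeano \cite{BCGT} treated bases of higher dimension.

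N\'eron's argument applies to the $\ell$-adic realization of any motivic class, but it again leaves a thin set of exceptions. For $K_2$, independence is usually proved by computing the regulator numerically, or asymptotically near a degenerate fibre. This is the method of Dokchitser, de Jeu and Zagier \cite{DJZ} and of Liu and de Jeu \cite{LdJ}. The asymptotic computation applies only to parameters with a conjugate close to the degenerate one. We know of no earlier theorem, for a general family, that confines the exceptions to a finite set.

Here is an example. Let $P=\prod_{i=1}^m(x-a_i)$ and $Q=\prod_{l=1}^n(y-b_l)$ have simple roots in $k$, with $m,n\geq2$. The equation
$$
C_t:\quad P(x)Q(y)=t
$$
defines a pencil of curves of genus $g=(m-1)(n-1)$ in $\mathbb{P}^1\times\mathbb{P}^1$. It carries the $g$ symbols
\begin{equation}\label{symbols}
\xi_{il}=\left\{\frac{x-a_i}{x-a_1},\frac{y-b_l}{y-b_1}\right\},\qquad 2\leq i\leq m,\quad 2\leq l\leq n .
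\end{equation}
This is one of the families of \cite{LdJ}, where the symbols are shown to be independent for small $|t|$. Corollary \ref{cor} shows that they are independent in $K_2(C_t)\otimes\Q$ for all but finitely many $t\in\overline{\Q}$.

To prove Theorem \ref{main} we bound the degree and the height of an exceptional point. For the degree we play its Galois conjugates against an o-minimal count, as in the method of Pila and Zannier \cite{PZ} and in \cite{MZ,BC16}. In those papers the coefficients of a relation must first be bounded. We know no such bound in $K$-theory, and we avoid it by counting for all real coefficients at once. This is possible because Griffiths transversality prevents a non-rigid regulator from vanishing along a real arc, by an argument akin to Beilinson's rigidity of regulators.

For the height we use that a non-rigid class has a non-zero residue at some cusp of $S$. We show that a point at which the class vanishes cannot be close to that cusp at any place, which bounds its height as in Runge's method (see \cite{Bom}). The link between residues and primes of bad reduction goes back to Bloch and Grayson \cite{BG} and to Schappacher and Scholl \cite{SS}. Our estimates must be uniform in the class and must also cover the primes where the family itself has bad reduction. The condition $j>\min\{a,d\}$ serves to handle these primes.

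\section{Preliminaries}\label{prelim}

We put $w=a-2j$, so that $w\leq-3$. We write $\overline S$ for the smooth compactification of $S$ and call the points of $\overline S\setminus S$ \emph{cusps}.

\subsection{Realizations}

We use the following standard properties of the cycle class maps; see \cite{Saito90,Saito96} for the Hodge theory, \cite{Jannsen} for the $\ell$-adic theory and \cite{Huber} for their compatibility. The constructions are $\Q$-linear in $\xi$ and commute with base change.

\begin{enumerate}[(a)]
\item Let $\sigma:k\to\C$. The local system $V=R^af_*\Q(j)$ on $S_\sigma$ is a polarizable variation of Hodge structure of weight $w$. Each $\xi\in H$ gives an extension of $\Q(0)$ by $V$ in the category of admissible variations of mixed Hodge structure. At a point $x$, its class as an extension of real mixed Hodge structures lies in $V_{x,\C}/(F^0+V_{x,\R})$ and is the regulator of $\xi$ on the fibre at $x$.
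\item Let $\ell$ be a prime. Each $\xi\in H$ gives an extension of $\Q_\ell$ by $V_\ell=R^af_*\Q_\ell(j)$ in the category of lisse sheaves on $S$. It spreads out to a model of $S$ over a ring of integers of $k$ with finitely many primes inverted.
\item Over $\C$, the local system underlying (a), tensored with $\Q_\ell$, is the one given by (b).
\end{enumerate}

The topological class $[\xi]\in H^1(S_\sigma,V)$ is the class of the extension of local systems in (a). By (c), its vanishing does not depend on $\sigma$.

Let $s$ be a closed point and $K=k(s)$. We call $\xi_s$ \emph{locally trivial} if, for $\ell=2,3$ and every finite place $u\nmid\ell$ of $K$, the fibre at $s$ of the extension (b) splits over $K_u$. The zero class is locally trivial.

\begin{lemma}\label{integral}
Integral classes are locally trivial.
\end{lemma}

\begin{proof}
Pull-back by an alteration and restriction to a finite extension of $K_u$ are split injective on the cohomology groups involved. So we may suppose that the class extends to a proper regular model over the integers of $K_u$, with special fibre $Y$. By proper base change its $\ell$-adic class comes from $H^{a+1}(Y,\Q_\ell(j))$. The geometric cohomology of $Y$ in degrees $a$ and $a+1$ has weights at most $a+1<2j$ by \cite{WeilII}, so this group is zero.
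\end{proof}

We will prove Theorem \ref{main} with locally trivial classes in place of integral ones. In this form both theorems may be proved after a finite \'etale base change and a finite extension of $k$. Indeed, pull-back is injective on $H^1(S_\sigma,V)$, and local triviality and the vanishing of regulators pass to the points above $s$. We therefore assume that
\begin{itemize}
\item all cusps are $k$-rational;
\item for $\ell=2,3$, the group $\pi_1(S)$ acts trivially modulo $\ell^2$ on a stable lattice of $V_\ell$.
\end{itemize}
A root of unity congruent to $1$ modulo $\ell^2$ equals $1$. Hence the monodromy around each cusp, which is quasi-unipotent, is unipotent. We write it as $e^N$.

\subsection{Residues}

By Deligne's semisimplicity theorem \cite{HodgeII} we have $V\cong V^{\mathrm{fix}}\oplus W$, where $V^{\mathrm{fix}}$ is constant and $W=V/V^{\mathrm{fix}}$ has no non-zero global sections. Likewise, let $W_\ell$ be the quotient of $V_\ell$ by its geometric invariants. Pushing out (a) and (b), we get extensions
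$$
0\to W\to E_\xi\to\Q(0)\to0,\qquad 0\to W_\ell\to \cE_\xi\to\Q_\ell\to0 .
$$
We call a vector of $E_\xi$ or $\cE_\xi$ a \emph{lift} if it maps to $1$. The \emph{residue} of $\xi$ at a cusp $c$ is
$$
\res_c(\xi)=Ne \bmod NW,
$$
where $e$ is any lift and $N$ is the logarithm of the monodromy at $c$. By (c), the kernel of $\res_c$ does not depend on $\sigma$ and can be computed with $\cE_\xi$.

We put $\Gamma=H/\Hrig$ and $\Gamma_\R=\Gamma\otimes\R$. These spaces have finite dimension.

\begin{lemma}\label{residues}
\begin{enumerate}[(i)]
\item The extensions $E_\xi$ and $\cE_\xi$ depend only on the image of $\xi$ in $\Gamma$.
\item The maps $\Gamma_\R\to H^1(S_\sigma,W_\R)$ and $\bigoplus_c\res_c$ are injective on $\Gamma_\R$.
\item If the regulator of $\xi\in\Hrig\otimes\R$ vanishes at one point of $S_\sigma$, it vanishes at all of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be rigid and let $E$ be the extension (a). The sequence
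$$
0\to V^{\mathrm{fix}}\to H^0(S_\sigma,E)\to\Q(0)\to0
$$
is then exact. By the theorem of the fixed part \cite{SZ} it is a sequence of mixed Hodge structures, and $E$ is the push-out of this constant extension. So $E_\xi$ splits. Since $V^{\mathrm{fix}}$ is a direct summand of each fibre of $V$, we also get (iii). The sheaf $\cE_\xi$ has a geometrically invariant lift by (c). This lift is unique, hence invariant under $\pi_1(S)$. This proves (i).

For any $\xi\in H$, the class $[\xi]$ is a Hodge class of type $(0,0)$ in the mixed Hodge structure $H^1(S_\sigma,V)$, see \cite{SZ}. The summand $H^1(S_\sigma,\Q)\otimes V^{\mathrm{fix}}$ has weights at most $w+2<0$, so $[\xi]$ lies in $H^1(S_\sigma,W)$. The kernel of the residues on this group is $H^1(\overline S_\sigma,\iota_*W)$, where $\iota$ is the inclusion of $S_\sigma$. By Zucker's theorem \cite{Zucker} it is pure of weight $w+1<0$, so it contains no non-zero Hodge class of type $(0,0)$. Both maps in (ii) are thus injective on $\Gamma$, and they remain so after tensoring with $\R$.
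\end{proof}

Fix a basis $\xi_1,\dots,\xi_r$ of $\Gamma$. For $\xi=\sum n_i\xi_i\in\Gamma_\R$, we let $E_\xi$ be the corresponding Baer combination of the $E_{\xi_i}\otimes\R$. It is a variation of real mixed Hodge structure, and lifts $e_i$ in the $E_{\xi_i}$ give a lift $\sum n_ie_i$ in $E_\xi$. We define
$$
Z_\sigma(\xi)=\{x\in S_\sigma(\C): F^0E_{\xi,x}\text{ contains a real lift}\}.
$$
This is the zero set of the $W$-component of the regulator. A real lift in $F^0$ is unique when it exists, because $F^0W\cap W_\R=0$. If $e$ is any lift in $F^0E_{\xi,x}$, then $\Ima e\in W_\R$, and
\begin{equation}\label{criterion}
x\in Z_\sigma(\xi)\quad\Longleftrightarrow\quad \Ima e\in F^0W_x+\overline{F^0W_x}.
\end{equation}
In particular $Z_\sigma(\xi)$ is a real analytic set.

\subsection{The Hodge filtration near a cusp}\label{limit}

Let $q=e^{2\pi iz}$ be a local coordinate at a cusp, with $z$ in an upper half-plane, and use a flat trivialization there. Admissibility \cite{SZ,Kashiwara} gives the following, for $W$ and for each $E_{\xi_i}$.

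The Hodge filtration is $F(z)=e^{zN}\Psi(q)$, where $\Psi$ is holomorphic at $q=0$. There is a rational filtration $M$ such that $(M,\Psi(0))$ is a mixed Hodge structure, on which $N$ is a morphism of type $(-1,-1)$. On $W$, the filtration $M$ is the monodromy filtration of $N$ centred at $w$. Finally, $0\to W\to E_{\xi_i}\to\Q(0)\to0$ is an exact sequence of these limit mixed Hodge structures.

\section{O-minimality and the number of zeros}

\begin{lemma}\label{noarc}
If $\xi\in\Gamma_\R$ is not zero, then $Z_\sigma(\xi)$ contains no non-constant real analytic arc.
\end{lemma}

\begin{proof}
Suppose that it contains such an arc $\gamma$, and let $e(t)$ be the real lift in $F^0$ at $\gamma(t)$. It depends analytically on $t$. Its derivative for the flat connection is real and lies in $W$. By Griffiths transversality it also lies in $F^{-1}$. But $F^{-1}W\cap\overline{F^{-1}W}=0$, since $w<-2$. So $e(t)$ is flat.

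Extend it to a flat real lift $e$ on the universal cover of $S_\sigma$. The image of $e$ in $E_\xi/F^0$ is holomorphic and vanishes on an arc, hence everywhere. The monodromy translates of $e$ at a given point are therefore all real lifts in $F^0$, and by uniqueness they coincide. Thus the class of $\xi$ in $H^1(S_\sigma,W_\R)$ is zero, contrary to Lemma \ref{residues}(ii).
\end{proof}

We work in the structure $\R_{\mathrm{an,exp}}$, which is o-minimal \cite{vdDM}. We need two consequences of o-minimality. A discrete definable set is finite, and the finite fibres of a definable family have bounded cardinality.

\begin{proposition}\label{count}
There is a constant $B$ such that $Z_\sigma(\xi)$ has at most $B$ points for every non-zero $\xi\in\Gamma_\R$.
\end{proposition}

\begin{proof}
Cover $S_\sigma(\C)$ by finitely many small closed discs and by one small punctured disc around each cusp. On a closed disc, choose a holomorphic frame of $F^0W$ and holomorphic lifts in the $F^0E_{\xi_i}$. In a flat trivialization their coordinates are restricted analytic functions.

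On a punctured disc, take $0\leq\mathrm{Re}\,z<1$. By \S\ref{limit} we can choose the frame and the lifts so that their coordinates are polynomials in $z$ whose coefficients are holomorphic at $q=0$. These are definable functions of $q$.

By \eqref{criterion}, the sets $Z_\sigma(\xi)$ thus form a definable family with parameter $\xi\in\Gamma_\R$. For $\xi\neq0$, the real analytic set $Z_\sigma(\xi)$ contains no arc by Lemma \ref{noarc}, so it is discrete by curve selection. It is therefore finite, and its cardinality is bounded independently of $\x i$.
\end{proof}

\section{The main estimate at the infinite places}

\begin{proposition}\label{arch}
Let $c$ be a cusp and let $\Omega\subset\Gamma_\R$ be a compact set on which $\res_c$ does not vanish. For each $\sigma$ there is a neighbourhood of $c$ in $\overline S_\sigma(\C)$ that meets none of the sets $Z_\sigma(\xi)$ with $\xi\in\Omega$.
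\end{proposition}

\begin{proof}
We use the notation of \S\ref{limit}. We will rescale condition \eqref{criterion} and pass to the limit.

\emph{Choice of a lift.} The map $\Gr_0^ME_{\xi_i}\to\Q(0)$ is a surjection of pure Hodge structures, so $1$ has a real preimage of type $(0,0)$. Represent it by $e_i\in\Psi^0(0)\cap M_0$, and extend $e_i$ to a holomorphic lift $e_i(q)\in\Psi^0(q)$. For $\xi=\sum n_i\xi_i$ put $e(q)=\sum n_ie_i(q)$, and write $e(0)=e'+ie''$ with $e',e''$ real. Then
$$
e''\in M_{-1}W_\R,\qquad b:=Ne'\in M_{-2}W_\R .
$$
The class $\bar b$ of $b$ in $\Gr^M_{-2}W$ is real of type $(-1,-1)$. All these vectors depend linearly on $\xi$.

We claim that
\begin{equation}\label{notimage}
\bar b\notin N\Gr_0^MW\qquad\text{if }\res_c(\xi)\neq0 .
\end{equation}
The residue is the class of $b$ in the mixed Hodge structure $W/NW$. It is also the class of $Ne(0)$, so it is real and lies in $F^{-1}$. If $\bar b$ were in $N\Gr_0^MW$, the residue would lie in $M_{-3}$. In a mixed Hodge structure $F^{-1}\cap\overline{F^{-1}}\cap M_{-3}=0$, and the claim follows.

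\emph{Rescaling.} By the Jacobson--Morozov theorem there is a splitting $W_\R\cong\Gr^MW_\R$ of $M$ that commutes with $N$. We use it to identify the two spaces. For $y>0$, let $g(y)$ act on $\Gr^M_m$ as multiplication by $y^{m/2}$. Then $g(y)\,yN\,g(y)^{-1}=N$.

Write $z=x+iy$ with $0\leq x<1$ and let $y\to\infty$. Let $\widehat F$ be the filtration induced by $\Psi(0)$ on $\Gr^MW$. Taking a basis of $\Psi^0(0)$ adapted to $M$, we see that $g(y)\Psi^0(0)$ tends to $\widehat F^0$. So does $g(y)\Psi^0(q)$, because $q$ decays exponentially while $g(y)^{\pm1}$ grow polynomially. Hence
$$
g(y)e^{-xN}F^0W(z)=e^{iN}g(y)\Psi^0(q)\longrightarrow A:=e^{iN}\widehat F^0 .
$$
The filtration $e^{iN}\widehat F$ is a pure Hodge structure of weight $w$ (see \cite[\S3]{CKS}), so $A\cap\overline A=0$. Since $g(y)e^{-xN}$ is real, it follows that
\begin{equation}\label{limspace}
g(y)e^{-xN}\bigl(F^0W(z)+\overline{F^0W(z)}\bigr)\longrightarrow A+\overline A .
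\end{equation}

Put $\psi(T)=T^{-1}\sin T$. We have $\Ima(e^{iyN}e(0))=y\,\psi(yN)b+\cos(yN)e''$, and $e(q)-e(0)$ is a vector of $W_\C$ of size $O(|q|)$. Therefore
\begin{equation}\label{limvector}
g(y)e^{-xN}\Ima\bigl(e^{zN}e(q)\bigr)=\psi(N)\,y\,g(y)b+\cos(N)\,g(y)e''+o(1)\longrightarrow\psi(N)\bar b ,
\end{equation}
uniformly for $\xi\in\Omega$.

\emph{Conclusion.} Suppose that the proposition is false. By the compactness of $\Omega$ and by \eqref{criterion}, \eqref{limspace} and \eqref{limvector}, there is $\xi\in\Omega$ with
$$
\psi(N)\bar b\in A+\overline A .
$$
As $-2\geq w$, we have the Lefschetz decomposition $\Gr_{-2}^MW=\Pi\oplus N\Gr_0^MW$, where $\Pi$ is the primitive part. Let $U=\bigoplus_{t\geq0}N^t\Pi^{-1,-1}$. This is a direct summand of $\Gr^MW$, compatibly with the real structure, the bigrading and $N$. Call $\pr$ the projection onto it.

All Hodge types in $U$ are of the form $(p,p)$ with $p\leq-1$. So $\pr$ kills $\widehat F^0$, and hence also $A$ and $\overline A$. We get $\psi(N)\pr(\bar b)=0$, and so $\pr(\bar b)=0$ because $\psi(N)$ is invertible. Since $\bar b$ has type $(-1,-1)$, its primitive component is $\pr(\bar b)$. Thus $\bar b\in N\Gr_0^MW$, contrary to \eqref{notimage}.
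\end{proof}

\section{Bounded height}

In this section we assume that $j>\min\{a,d\}$.

Fix a proper regular model $\mathcal S$ of $\overline S$ over the integers of $k$. After blowing up we may suppose that the sections defined by the cusps are disjoint. Let $T$ be a finite set of finite places of $k$ containing those above $2$. We take it so large that, away from $T$, the model is smooth and the $2$-adic sheaves $\cE_{\xi_i}$ are lisse on the complement of the cusps. To a finite place $v$ we attach the prime $\ell=2$ if $v\nmid2$, and $\ell=3$ otherwise.

For a closed point $s$, let $\Gamma_s\subseteq\Gamma$ be the image of the space of $\xi\in H$ such that $\xi_s$ is locally trivial.

\begin{lemma}\label{finiteplace}
Let $c$ be a cusp and $v$ a finite place of $k$. There are $\Q$-linear maps $\partial,\partial'$ from $\Gamma$ to a finite-dimensional $\Q$-vector space $L$ with the following properties.
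\begin{enumerate}[(i)]
\item We have $\ker\partial\subseteq\ker\res_c$.
\item If $v\notin T$, then $\partial'=0$.
\item Let $s$ be a closed point of $S$ and $u\mid v$ a place of $k(s)$ with ramification index $\alpha$. Suppose that $s$ meets $c$ in $\mathcal S$ at $u$, with intersection multiplicity $\beta>0$. Then
$$
\beta\,\partial(\xi)+\alpha\,\partial'(\xi)=0\qquad\text{for all }\xi\in\Gamma_s .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_0$ be the point where the section $c$ meets the fibre at $v$, and let $R$ be the henselization of $\mathcal S$ at $x_0$. A uniformizer $\varpi$ at $v$ and a local equation $q$ of the section form a regular system of parameters of $R$. No other cusp passes through $x_0$, so $\Spec R[1/\varpi q]$ maps to $S$. Let $G$ be its fundamental group and let $I$ be the kernel of the map from $G$ to the Galois group of the residue field. Call $\nu$ the cardinality of this field and fix $\Phi\in G$ lifting the arithmetic Frobenius.

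By our choice of base in Section \ref{prelim}, the group $G$ acts on each $\cE_\xi$ through a pro-$\ell$ group. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, the Kummer characters $t_q$ and $t_\varpi$ identify the maximal pro-$\ell$ quotient of $I$ with $\Z_\ell(1)^2$. We trivialize $\Z_\ell(1)$.

In this quotient, $\Phi$ conjugates each element to its $\nu$-th power. So the eigenvalues of elements of $I$ on $\cE_\xi$ are roots of unity. They are congruent to $1$ modulo $\ell^2$, hence equal to $1$. Thus $I$ acts by
$$
\exp(t_qN_q+t_\varpi N_\varpi),
$$
where $N_q$ and $N_\varpi$ are commuting nilpotent operators with image in $W_\ell$. Conjugation by $\Phi$ multiplies both by $\nu$. The operator $N_q$ is the logarithm of the geometric monodromy at $c$. If $v\notin T$, then $N_\varpi=0$.

Now take a point of $S$, over a finite extension $K$ of $k_v$, which reduces to $x_0$. Let $\alpha$ and $\beta$ be the orders in $K$ of $\varpi$ and of the value of $q$. The inertia group of $K$ acts on $\cE_\xi$ by $\exp\bigl(t(\beta N_q+\alpha N_\varpi)\bigr)$, where $t$ is its $\ell$-adic tame character. A Frobenius element of $K$ acts by $\Phi^m\exp(N')$, where $m$ is the residue degree and $N'$ is a linear combination of $N_q$ and $N_\varpi$. We have
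\begin{equation}\label{conjugate}
\Phi^m\exp(N')=h\,\Phi^m h^{-1},\qquad h=\exp\bigl((\nu^{-m}-1)^{-1}N'\bigr).
\end{equation}

Let $Y$ be a smooth projective variety of dimension $d$ over $K$. The eigenvalues of a geometric Frobenius element on $H^a(Y_{\overline K},\Q_\ell)$ are Weil numbers of weight at most $2\min\{a,d\}$. This follows from the weight spectral sequence \cite{RZ} and de Jong's alterations \cite{dJ}. As $j>\min\{a,d\}$, no eigenvalue on $H^a(Y_{\overline K},\Q_\ell(j))$ is a root of unity. Apply this to the fibre of $f$ at the point $q=\varpi$. By \eqref{conjugate}, no eigenvalue of $\Phi$ on $W_\ell$ is a root of unity.

It follows that $\cE_\xi$ has a unique lift $e_\xi$ fixed by $\Phi$, and that this is also the only lift fixed by $\Phi^m$. We define
$$
\partial(\xi)=N_qe_\xi,\qquad \partial'(\xi)=N_\varpi e_\xi .
$$
By the uniqueness of $e_\xi$, these are $\Q$-linear maps from $\Gamma$ to $W_\ell$. We let $L$ be the span \emph{over $\Q$} of their images. Properties (i) and (ii) are clear.

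For (iii), take $K=k(s)_u$ and $\xi\in\Gamma_s$. Then $\cE_\xi$ has a lift fixed by the Galois group of $K$. By \eqref{conjugate} it must be $he_\xi$. Being fixed by inertia, it is killed by $\beta N_q+\alpha N_\varpi$. This operator commutes with $h$, so it also kills $e_\xi$.
\end{proof}

Since $L$ is a $\Q$-vector space, the $\ell$-adic relation in (iii) can be read with real coefficients and estimated with a real norm. This is what gives uniformity in $\xi$.

Let $h_c$ be the Weil height on $\overline S$ attached to the divisor $c$. We normalize it as
$$
h_c(s)=\frac1{[k(s):\Q]}\Bigl(\sum_u\beta_u\log \mathrm{N}u+\sum_{\tau:k(s)\to\C}\lambda_\tau(s)\Bigr).
$$
Here $\beta_u$ is the intersection multiplicity of $s$ and $c$ in $\mathcal S$ at the finite place $u$. The term $\lambda_\tau(s)$ is the value at $\tau(s)$ of a fixed archimedean Weil function for $c$, which is bounded outside any neighbourhood of $c$.

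\begin{proposition}\label{height}
Let $c$ be a cusp and let $\Omega\subset\Gamma_\R$ be a compact set on which $\res_c$ does not vanish. There is a constant $C$ with the following property. Let $s$ be a closed point and let $\xi\in\Omega\cap(\Gamma_s\otimes\R)$. If $\tau(s)\in Z_{\tau|k}(\xi)$ for every $\tau:k(s)\to\C$, then $h_c(s)\leq C$.
\end{proposition}

\begin{proof}
By Proposition \ref{arch}, the points $\tau(s)$ avoid a fixed neighbourhood of $c$. So the terms $\lambda_\tau(s)$ are bounded.

Let $v$ be a finite place of $k$, and extend the maps of Lemma \ref{finiteplace} to $\R$-linear maps $\Gamma_\R\to L\otimes_\Q\R$. Property (i) persists, so $\partial$ does not vanish on $\Omega$. The relation (iii) holds on $\Gamma_s\otimes\R$.

If $v\notin T$, then (ii) and (iii) force $\beta_u=0$ for all $u\mid v$. If $v\in T$, fix a norm on $L\otimes_\Q\R$ and let $C_v$ be the maximum of $\|\partial'\|/\|\partial\|$ on $\Omega$. Then (iii) gives $\beta_u\leq C_v\alpha_u$, where $\alpha_u$ is the ramification index. Hence
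$$
\sum_{u\mid v}\beta_u\log\mathrm{N}u\leq C_v\,[k(s):k]\log\mathrm{N}v .
$$
Summing over the finite set $T$ gives the bound.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{degree}}

Let $s$ be a closed point. Suppose that a class in $H\otimes\R$ has zero regulator at $s$ and has non-zero image $\xi$ in $\Gamma_\R$. Then
\begin{equation}\label{allconj}
\tau(s)\in Z_{\tau|k}(\xi)\qquad\text{for every }\tau:k(s)\to\C .
\end{equation}
Fix $\sigma:k\to\C$. Its $[k(s):k]$ extensions to $k(s)$ give distinct points of $Z_\sigma(\xi)$. By Proposition \ref{count} we have $[k(s):k]\leq B$, and Theorem \ref{degree} is proved.

Now assume that $j>\min\{a,d\}$. Call $s$ \emph{exceptional} if \eqref{allconj} holds for some non-zero $\xi\in\Gamma_s\otimes\R$. By Lemma \ref{integral}, every point at which (i) or (ii) of Theorem \ref{main} fails is exceptional. We must show that there are finitely many exceptional points.

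Fix norms on $\Gamma_\R$ and on the targets of the residue maps. By Lemma \ref{residues}(ii) there is $\kappa>0$ such that the unit sphere of $\Gamma_\R$ is covered by the compact sets
$$
\Omega_c=\{\xi:\ \|\xi\|=1,\ \|\res_c(\xi)\|\geq\kappa\},
$$
where $c$ runs over the cusps. Let $s$ be exceptional. After scaling, the corresponding $\xi$ lies in some $\Omega_c$. Proposition \ref{height} then bounds $h_c(s)$ independently of $s$ and $\xi$, and we have seen that $[k(s):k]\leq B$. There are finitely many cusps and each is an ample divisor. Northcott's theorem now gives Theorem \ref{main}. \qed

\section{Proof of Corollary \ref{cor} and the example}

Suppose that the regulators of $\xi_1,\dots,\xi_r\in H$ are independent at a point $x\in S_\sigma(\C)$, and let $s\notin\Sigma$. If either assertion of the corollary fails at $s$, then Theorem \ref{main} gives a non-trivial real combination $\xi$ of the $\xi_i$ that lies in $\Hrig\otimes\R$ and has $r_s(\xi_s)=0$. By Lemma \ref{residues}(iii), whose proof does not use the base change, the regulator of $\xi$ vanishes at $x$. This is a contradiction. \qed

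Finally we check the hypothesis of the corollary for the symbols \eqref{symbols}, following the limit computation of \cite{LdJ}. Let $S$ be the open set of $t\neq0$ for which $C_t$ is smooth. The zeros and poles of the first entry of $\xi_{il}$ lie on $y=\infty$, where the second entry equals $1$. The same holds with the two entries exchanged. So all tame symbols are trivial and $\xi_{il}\in H$.

Up to a non-zero constant, the regulator of a symbol $\{\varphi,\chi\}$ is the functional
$$
\delta\longmapsto\int_\delta\bigl(\log|\varphi|\,d\arg\chi-\log|\chi|\,d\arg\varphi\bigr)
$$
on $H_1(C_t(\C),\Z)$. For small $|t|$ and $i,l\geq2$, let $\delta_{il}$ be the loop on $C_t$ near $(a_i,b_l)$ given by $|x-a_i|=|t|^{1/2}$. Along this loop, $x-a_i$ and $y-b_l$ have size comparable to $|t|^{1/2}$ and winding numbers $1$ and $-1$. Every other linear factor of $P$ or $Q$ is a non-zero constant up to $O(|t|^{1/2})$. Hence the regulator of $\xi_{i'l'}$ takes on $\delta_{il}$ the value $-2\pi\log|t|+O(1)$ if $(i',l')=(i,l)$, and $O(1)$ otherwise. The matrix of these values is invertible for small $|t|$, as required.

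\end{document}
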